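# Higher-Order Cheeger Cuts and Normalised Cuts in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The higher-order Cheeger inequality, in the sharp form recently proved by Li, states that every graph contains $k$ disjoint sets of conductance $O(\sqrt{\lambda_k\log k})$, where $\lambda_k$ is the $k$th eigenvalue of the normalised Laplacian. For $k=2$, such sets can be found in nearly-linear time. For general $k$, however, the known constructions start from $k$ eigenvectors, and their running time grows polynomially with $k$. In this paper, we find exactly $k$ such sets in time $m\log^{O(1)}n$, for every $k$ and every graph with $n$ vertices, $m$ edges and polynomially bounded weights. No eigenvalue gap or cluster structure is assumed. We also strengthen the inequality itself: the conductances of our sets sum to $O(\sqrt{\log k})\sum_{i\le k}\sqrt{\lambda_i}$. This gives a Cheeger inequality for the $k$-way normalised cut, with the optimal dependence on $k$.

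## 1 Introduction

Finding several sparse cuts in a graph is a basic task in algorithm design and data analysis. The higher-order Cheeger inequality relates this task to the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of the normalised Laplacian. If $\rho(k)$ is the least value such that the graph has $k$ disjoint sets of conductance at most $\rho(k)$, then
$$\lambda_k/2\le\rho(k)\le O\big(\sqrt{\lambda_k\log k}\big).$$
The proofs of this inequality and its predecessors [LOT14, LRTV12, Li26] are built from two steps.

1. Map the vertices to $\mathbb R^k$ with the bottom $k$ eigenvectors.
2. Partition the embedded points at random, and extract a sparse cut from each part.

Both steps are slow when $k$ is large. Writing down the embedding takes $\Omega(nk)$ time, and so does comparing every point with $\Omega(k)$ random centres. To our knowledge, it has remained open whether the Cheeger guarantee can be achieved in nearly-linear time for all $k$, even if we ask for only $\Omega(k)$ sets.

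In this paper, we settle this question. We find exactly $k$ disjoint sets in $\widetilde O(m)$ time, and their conductances $\Phi(S_1)\le\dots\le\Phi(S_k)$ satisfy
$$\sum_{i=j}^k\Phi(S_i)\le O\big(\sqrt{\log k}\big)\sum_{i=j}^k\sqrt{\lambda_i}\qquad\text{for every }1\le j\le k.$$
The case $j=k$ is the sharp higher-order Cheeger inequality. The case $j=1$ gives a worst-case guarantee for the normalised cut, the objective that spectral clustering relaxes. If some $k$-way partition has average conductance $\nu$, we find one with average conductance $O(\sqrt{\nu\log k})$.

### 1.1 Sketch of Our Approach

Our starting point is an idea of Macgregor [Mac23]: running the power method on a few Gaussian vectors produces a random projection of the spectral embedding, so the eigenvectors are never needed. Macgregor uses this to recover the clusters of a graph with a large eigenvalue gap. For arbitrary graphs, we combine it with three further ingredients.

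1. **An embedding that needs no gap.** We run the power method on an approximate resolvent of the Laplacian and take a fixed linear combination of the iterates. The result need not approximate any eigenspace. Nevertheless, it varies slowly along edges and is spread over many directions, which is all that rounding requires.
2. **Rounding by local search.** We repeatedly remove one connected component of the vertices captured by a random region. Searching from a random vertex favours large components, and we cancel this bias exactly by giving the search a random budget. This preserves the optimal $\sqrt{\log k}$ loss and takes nearly-linear time.
3. **Reaching exactly $k$ sets.** Each set that we find either contains a subset with a large internal spectral gap, or breaks into many sparse cuts. We keep the subsets of the first kind, and steer the next embedding away from them with a diagonal penalty.

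We run this procedure at geometrically increasing eigenvalue scales, and charge the sets created at each scale to the eigenvalues above the previous scale. Theorem 3.1 states the resulting guarantee.

### 1.2 Related Work

Lee, Oveis Gharan and Trevisan [LOT14] and Louis et al. [LRTV12] find $\Omega(k)$ disjoint sets of conductance $O(\sqrt{\lambda_k\log k})$ in polynomial time. We follow [LOT14] in partitioning by direction and then sweeping by norm.

For exactly $k$ sets, the factor $k^2$ of [LOT14] was improved to $\log^{3/2}k$ in Lau's manuscript [Lau], and to the optimal $\sqrt{\log k}$ by Li [Li26]. Li's paper is the closest to ours. Stable sets, and the plan of reducing the number of missing sets geometrically, come from these two works. Li also imposes one linear constraint for each set with a large internal gap, as we do. Our result goes further in two ways. Firstly, Li's construction manipulates $k$ eigenvectors and $k\times k$ Gram matrices, whereas ours takes nearly-linear time. Secondly, we bound every tail sum of the conductances. For the normalised cut, Li's theorem gives $O(k\sqrt{\lambda_k\log k})$, which can exceed our bound by a factor of order $k$.

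Peng, Sun and Zanetti [PSZ17] and Macgregor [Mac23] give fast clustering algorithms for well-clustered graphs. Tremblay et al. [TPGV16] apply polynomial low-pass filters to random vectors. None of these works bounds the conductance of the output on arbitrary graphs.

Sun, Zhang and Zhou [SZZ26] find fewer than $k$ parts of conductance $O(k^6\sqrt{\lambda_{k-1}})$ in $\widetilde O(mk^2)$ time, with an additional guarantee on inner conductance. Our trimming step uses their flow network, which is based on the fair cuts of [LNPS23]. There are also multiplicative approximation algorithms for $k$-way cut objectives [LM14, HHMRV24]. Their ratios grow with $n$, so they are incomparable with Cheeger-type bounds.

Our rounding is a form of correlated sampling [KT02, Hol07] and is related to ball carving [CCGGP98]. Chazelle, Rubinfeld and Trevisan [CRT05] use randomly truncated searches to count connected components, and we adapt that idea to sample a partition.

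## 2 Preliminaries

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and $m$ edges, and fix an integer $2\le k\le n$. Self-loops are allowed, the weights are positive integers bounded by $\mathrm{poly}(n)$, and every degree $d(v)$ is positive. We write $\mathrm{vol}(S)=\sum_{v\in S}d(v)$ and $\partial(S)=w(S,V\setminus S)$.

Let $\mathbf D$ be the degree matrix and $\mathbf L$ the Laplacian. The normalised Laplacian $\mathbf N=\mathbf D^{-1/2}\mathbf L\mathbf D^{-1/2}$ has eigenvalues $0=\lambda_1\le\dots\le\lambda_n\le2$. For $U\subseteq V$, let $\mathbf I_U$ be the diagonal indicator matrix of $U$. For a non-zero vector $y$, let $\bar y=y/\|y\|$.

The notation $\widetilde O(\cdot)$ hides a fixed power of $\log n$, and no dependence on $k$. High probability means at least $1-n^{-c}$ for any desired constant $c$. Operations on real numbers, including sampling uniform and Gaussian variables, have unit cost.

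### 2.1 Conductance and the Graph Spectrum

As in [LOT14, Li26], the conductance of a non-empty set $S$ is $\Phi(S)=\partial(S)/\mathrm{vol}(S)$. The *internal gap* of $S$ is
$$\gamma(S)=\min_f\frac{\sum_{\{u,v\}\in E:\,u,v\in S}w(u,v)(f(u)-f(v))^2}{\sum_{v\in S}d(v)f(v)^2},$$
where $f$ ranges over non-zero functions on $S$ with $\sum_{v\in S}d(v)f(v)=0$. We set $\gamma(S)=\infty$ if $|S|=1$. We use the classical Cheeger algorithm in the following form.

**Lemma 2.1** ([Chu97, ST14]). *Let $\beta>0$, and let $S$ be a non-empty set with $m_S$ incident edges. There is an $\widetilde O(m_S)$ time procedure $\mathrm{Split}(S,\beta)$ which, with high probability, either correctly reports that $\gamma(S)>\beta$, or partitions $S$ into non-empty sets $A,B$ with*
$$w(A,B)\le2\sqrt\beta\,\min\{\mathrm{vol}(A),\mathrm{vol}(B)\}.$$

Indeed, $\gamma(S)$ is the second eigenvalue of $G[S]$ with self-loops added to restore the degrees. If this graph is disconnected, we split off a component. Otherwise, the inverse power method finds $f$ with quotient at most $2\gamma(S)$, and a sweep over $f$ gives a cut of ratio at most $2\sqrt{\gamma(S)}$. We take the best of $O(\log n)$ runs and compare its ratio with $2\sqrt\beta$.

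### 2.2 The Normalised Cut Objective

The normalised cut [SM00, vL07] of a partition of $V$ into $k$ non-empty sets is
$$\mathrm{NCut}(A_1,\dots,A_k)=\sum_{i=1}^k\Phi(A_i).$$
The vectors $\mathbf D^{1/2}\mathbf 1_{A_i}/\sqrt{\mathrm{vol}(A_i)}$ are orthonormal and have Rayleigh quotients $\Phi(A_i)$. By Ky Fan's principle,
$$\mathrm{NCut}(A_1,\dots,A_k)\ge\sum_{i=1}^k\lambda_i.\tag{1}$$

### 2.3 Solvers, Projections and Fair Cuts

We use three further results as black boxes.

**Lemma 2.2** ([ST14]). *Let $\mathbf A$ be the sum of $\mathbf L$ and a positive diagonal matrix. With high probability, one can construct in $\widetilde O(m)$ time a symmetric linear operator $\mathbf Z$ with $0.9\mathbf A^{-1}\preceq\mathbf Z\preceq\mathbf A^{-1}$ which can be applied to a vector in $\widetilde O(m)$ time.*

**Lemma 2.3** ([JL84, IM98]). *Fix at most $2n+1$ points in $\mathbb R^n$. Let $\mathbf X\in\mathbb R^{n\times l}$ have independent standard Gaussian entries, for a sufficiently large $l=\Theta(\log n)$. With probability at least $0.99$, the map $x\mapsto\mathbf X^\top x/\sqrt l$ multiplies every pairwise distance by a factor in $[0.9,1.1]$.*

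**Lemma 2.4** ([LNPS23]). *Given an undirected network with a source, a sink and polynomially bounded capacity ratio, one can compute a 2-fair cut in nearly-linear time with high probability. This is a source–sink cut for which some feasible flow uses at least half of the capacity of every cut edge, in the direction of the sink side.*

## 3 Algorithm Description and Analysis

In this section, we describe the embedding and the partitioning procedure, and then combine them to prove the main theorem. The proofs of the lemmas are in the Appendix.

We fix the constants $K=2400\cdot6^{10}$ and $C_0=2\cdot6^{10}(2720+3\sqrt K)$. For a *scale* $\theta>0$, we use two conductance thresholds,
$$\phi(\theta)=C_0\sqrt{\theta\ln k}\qquad\text{and}\qquad\psi(\theta)=2720\sqrt{\theta\ln k}+1200\,\phi(\theta)/K.$$
Since $2\le3\sqrt{\ln k}$, they satisfy
$$6^{10}\big(\psi(\theta)+2\sqrt{K\theta}\big)\le\phi(\theta).\tag{2}$$

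### 3.1 Embedding the Vertices with the Power Method

Let $U$ be the union of the sets found so far. We want an embedding that captures the eigenvalues below $\theta$ and puts little mass on $U$. A single matrix power weights these eigenvalues very unevenly, so we use the polynomial
$$p(x)=\sum_{t/2\le i\le t}\binom ti x^i(1-x)^{t-i},\qquad t=\lceil8\ln(4n)\rceil.$$
It is close to $1$ on $[3/4,1]$ and close to $0$ on $[0,1/4]$.

> **Algorithm 1:** $\mathrm{Embed}(U,\theta)$
>
> 1. Construct $\mathbf Z$ by Lemma 2.2 for $\mathbf A=\mathbf L+K\theta\mathbf D\mathbf I_U+10\theta\mathbf D$, and let $\mathbf M=10\theta\,\mathbf D^{1/2}\mathbf Z\mathbf D^{1/2}$.
> 2. Sample $\mathbf X\in\mathbb R^{n\times l}$ as in Lemma 2.3.
> 3. Compute $\mathbf M\mathbf X,\dots,\mathbf M^t\mathbf X$ with the power method.
> 4. Return the rows $\{y_v\}_{v\in V}$ of $\mathbf D^{-1/2}p(\mathbf M)\mathbf X/\sqrt l$.

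This takes $\widetilde O(m)$ time. We define the *mass* of a vertex by $\mu(v)=d(v)\|y_v\|^2$, and extend $\mu$ additively to sets.

**Lemma 3.1.** *Let $U$ be a union of $r\ge0$ disjoint sets, each with internal gap at least $K\theta$. Suppose that $\lambda_{r+h}\le\theta$ for an integer $h\ge1$. With probability at least $0.9$, every $y_v$ is non-zero and the following hold.*

1. $\mu(V)\ge0.4h$.
2. $\sum_{\{u,v\}\in E}w(u,v)\|y_u-y_v\|^2+K\theta\,\mu(U)\le75\,\theta\,\mu(V)$.
3. *For every vertex $u$, we have* $\mu(\{v:\|\bar y_u-\bar y_v\|\le1/2\})\le5$.

### 3.2 Partitioning the Embedding by Local Search

Suppose that each vertex $v$ has a probability density $g_v$ on $\mathbb R^l$. Let
$$R_v=\{(z,z')\in\mathbb R^l\times\mathbb R:0<z'<g_v(z)\}$$
be the region under its graph. Writing $|\cdot|$ for Lebesgue measure, we have $|R_v|=1$ and $|R_u\cap R_v|=1-\delta(u,v)$, where $\delta(u,v)$ is the total variation distance between $g_u$ and $g_v$.

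Let $a(v)$ be one plus the number of neighbours of $v$, and let $a(S)=\sum_{v\in S}a(v)$. This is the cost of exploring $S$.

> **Algorithm 2:** $\mathrm{Carve}(\{g_v\}_{v\in V})$
>
> Set $W\gets V$. While $W\ne\emptyset$, perform the following step.
>
> 1. Sample $v\in W$ with probability $a(v)/a(W)$. Sample $\omega$ uniformly from $R_v$, and $\xi$ uniformly from $(0,1]$.
> 2. By breadth-first search, explore the component $P$ of $v$ in the subgraph induced by $\{u\in W:\omega\in R_u\}$. Abandon the search as soon as the discovered vertices have total $a$-value above $1/\xi$.
> 3. If the search was not abandoned, output $P$ as a part and set $W\gets W\setminus P$.

The search starts in a given component $P$ with probability proportional to $a(P)$, and completes with probability $1/a(P)$. These factors cancel, which leads to the following lemma.

**Lemma 3.2.** *Algorithm 2 returns a random partition of $V$ with the following properties.*

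1. *Any two vertices $u,v$ lie in the same part with probability at most $1-\delta(u,v)$.*
2. *The endpoints of an edge $\{u,v\}$ lie in different parts with probability at most $2\delta(u,v)$.*
3. *The expected number of operations, including density evaluations and samples, is $O(m\log n)$.*

We apply this to Gaussians centred on the directions of the embedded points. For $P\subseteq V$ and $\tau\ge0$, let $P_\tau=\{v\in P:\|y_v\|^2>\tau\}$.

> **Algorithm 3:** $\mathrm{FindSets}(U,\theta)$
>
> Perform $\Theta(\log n)$ independent trials of the following, and return the largest family found.
>
> 1. Let $\{y_v\}\gets\mathrm{Embed}(U,\theta)$, and let $g_v$ be the density of $\mathrm N(\sigma\bar y_v,\mathbf I)$, where $\sigma=\sqrt{32\ln k}$.
> 2. Run $\mathrm{Carve}(\{g_v\})$. The trial yields no sets if some $y_v$ is zero, or if Carve exceeds $100$ times its bound in Lemma 3.2.
> 3. From each part $P$, select one non-empty set of the form $P_\tau\setminus U$ with conductance at most $\psi(\theta)$, if there is one.

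### 3.3 The Fast Multiway Cheeger Algorithm

Following [Lau, Li26], up to a factor of $2$, we call a non-empty set $S$ *$\alpha$-stable* if
$$w(A,V\setminus S)\le2w(A,S\setminus A)+\alpha\,\mathrm{vol}(A)\qquad\text{for all }A\subseteq S.\tag{3}$$
Taking $A=S$ shows that $\Phi(S)\le\alpha$. Moreover, (3) gives $\partial(A)\le3w(A,S\setminus A)+\alpha\,\mathrm{vol}(A)$. Hence, if $\mathrm{Split}(S,\beta)$ returns $A$ and $B$, then
$$\max\{\Phi(A),\Phi(B)\}\le\alpha+6\sqrt\beta.\tag{4}$$

We call $S$ *certified at scale $\theta$* if it is $\phi(\theta)$-stable and $\gamma(S)\ge K\theta$. The procedure Refine, given by Lemma 3.4 below, turns each set returned by FindSets into either one certified set or $512$ stable *pieces*. Algorithm 4 is the complete algorithm, and we call an iteration of its main loop a *phase*.

> **Algorithm 4:** $\mathrm{FastMultiwayCheeger}(G,k)$
>
> Let $\mathcal F$ be the family of connected components of $G$. If $|\mathcal F|\ge k$, return any $k$ of them. Set $\theta\gets\mathrm{vol}(V)^{-2}$.
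>
> While $|\mathcal F|<k$ and $\theta<2$:
>
> 1. Set $\theta\gets4\theta$ and $\Delta\gets k-|\mathcal F|$.
> 2. Run $\mathrm{Split}(S,K\theta)$ on every $S\in\mathcal F$. If at least $\Delta$ sets are split, replace exactly $\Delta$ of them by their two sides and return $\mathcal F$.
> 3. Let $\mathcal O$ be the family of sets that were not split. Set $\mathcal C\gets\mathcal O$ and $\mathcal F\gets\mathcal O$.
> 4. Repeat for $\lfloor512\ln k\rfloor+1$ rounds:
>    - Let $U$ be the union of the sets in $\mathcal C$, and apply Refine to $\mathrm{FindSets}(U,\theta)$.
>    - Add the resulting certified sets to $\mathcal C$.
>    - Let $\mathcal F'$ consist of $\mathcal C$ and the pieces from this round. If $|\mathcal F'|>|\mathcal F|$, set $\mathcal F\gets\mathcal F'$.
> 5. Delete sets of $\mathcal F\setminus\mathcal O$ until $|\mathcal F|\le k$.
>
> Return $\mathcal F$.

**Theorem 3.1.** *Algorithm 4 runs in $\widetilde O(m)$ time. With high probability, it returns $k$ disjoint non-empty sets which, numbered so that $\Phi(S_1)\le\dots\le\Phi(S_k)$, satisfy*
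$$\sum_{i=j}^k\Phi(S_i)\le8C_0\sqrt{\ln k}\,\sum_{i=j}^k\sqrt{\lambda_i}\qquad\text{for every }1\le j\le k.$$
*In particular, every $S_i$ has conductance $O(\sqrt{\lambda_k\log k})$.*

**Corollary 3.1.** *With high probability, one can find in $\widetilde O(m)$ time a partition of $V$ into exactly $k$ non-empty sets with*
$$\sum_{i=1}^k\lambda_i\le\mathrm{NCut}(A_1,\dots,A_k)\le16C_0\sqrt{\ln k}\,\sum_{i=1}^k\sqrt{\lambda_i}.$$
*If the optimal $k$-way partition has average conductance $\nu$, then this partition has average conductance at most $16C_0\sqrt{\nu\ln k}$.*

**Remark 3.1.** The factor $\sqrt{\ln k}$ is optimal in both eigenvalue bounds. In the noisy hypercube of [LOT14, Section 4.4], every set of volume at most $2\,\mathrm{vol}(V)/k$ has conductance $\Omega(\sqrt{\lambda_k\log k})$. At least half of any $k$ disjoint sets are this small.

**Remark 3.2.** The upper bound on the weights affects only the running time. By scaling and continuity, sets satisfying these inequalities exist for arbitrary positive real weights.

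In the rest of this section, we derive the theorem from three lemmas. The first says that one call to FindSets supplies a constant fraction of the missing sets.

**Lemma 3.3.** *Algorithm 3 runs in $\widetilde O(m)$ time and returns disjoint non-empty subsets of $V\setminus U$ of conductance at most $\psi(\theta)$. Suppose that $U$ is a union of $r\ge0$ disjoint sets certified at scale $\theta$, and that $\lambda_{r+h}\le\theta$ for an integer $1\le h\le k$. Then, with high probability, it returns at least $h/256$ sets.*

**Lemma 3.4.** *There is an $\widetilde O(m)$ time procedure* Refine *which takes disjoint non-empty sets of conductance at most $\psi(\theta)$. With high probability, for each input set $T$ it returns either one subset of $T$ certified at scale $\theta$, or $512$ disjoint $\phi(\theta)$-stable subsets of $T$.*

Let $\kappa(\theta)=|\{i\le k:\lambda_i\le\theta\}|$. The third lemma shows that the family $\mathcal F$ keeps pace with this count.

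**Lemma 3.5.** *With high probability, whenever Algorithm 4 tests its loop condition, $\mathcal F$ consists of at least $\kappa(\theta)$ disjoint $\phi(\theta)$-stable sets.*

*Proof of Theorem 3.1.* There are $O(\log n)$ phases, each with $O(\log k)$ rounds. A round takes $\widetilde O(m)$ time. So does Step 2, because the sets in $\mathcal F$ are disjoint. This proves the running time bound.

If $G$ has at least $k$ components, the returned sets have conductance zero. Otherwise, assume that Lemma 3.5 holds and that every call to Split succeeds. Since $\kappa(\theta)=k$ for $\theta\ge2$, the algorithm returns exactly $k$ disjoint non-empty sets.

Consider the phase with scale $\theta$, and let $N(\theta)=|\{i\le k:\lambda_i>\theta/4\}|$. By Lemma 3.5,
$$\Delta\le k-\kappa(\theta/4)=N(\theta).$$
We claim that the phase ends with at most $2N(\theta)$ newly created sets in $\mathcal F$, each of conductance at most $\phi(\theta)$. There are two cases.

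- If the algorithm returns in Step 2, there are $2\Delta$ new sets. Their parents are $\phi(\theta/4)$-stable, so by (4) and (2) their conductance is at most $\phi(\theta)/2+6\sqrt{K\theta}\le\phi(\theta)$.
- Otherwise $|\mathcal O|>k-2\Delta$. After Step 5 we have $\mathcal O\subseteq\mathcal F$ and $|\mathcal F|\le k$, so there are fewer than $2\Delta$ new sets. They are $\phi(\theta)$-stable by Lemma 3.5.

Every returned set is either a component of $G$ or was created in some phase. Fix $j$ and let $s=k-j+1$. The number of indices $j\le i\le k$ with $\lambda_i>\theta/4$ is exactly $\min\{s,N(\theta)\}$. Summing over the scales of the phases,
$$\sum_{i=j}^k\Phi(S_i)\le\sum_\theta\min\{s,2N(\theta)\}\,\phi(\theta)\le2\sum_{i=j}^k\ \sum_{\theta<4\lambda_i}\phi(\theta).$$
The value of $\phi(\theta)$ doubles from one phase to the next, so the inner sum is at most $4C_0\sqrt{\lambda_i\ln k}$. ∎

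*Proof of Corollary 3.1.* Renumber the sets of Theorem 3.1 so that $S_1$ has the largest volume. Let $A_i=S_i$ for $i\ge2$, and let $A_1\supseteq S_1$ contain all other vertices. Then $\partial(A_1)\le\sum_{i\ge2}\partial(S_i)$ and $\mathrm{vol}(A_1)\ge\mathrm{vol}(S_i)$ for every $i$. Therefore $\Phi(A_1)\le\sum_{i\ge2}\Phi(S_i)$, and the upper bound follows from the case $j=1$ of the theorem. The lower bound is (1). Finally, Cauchy–Schwarz and (1) give $\sum_{i\le k}\sqrt{\lambda_i}\le(k\sum_{i\le k}\lambda_i)^{1/2}\le k\sqrt\nu$. ∎

## 4 Conclusion

We have shown that the sharp higher-order Cheeger inequality can be realised in nearly-linear time for every number of sets, and that it extends to the normalised cut. Thus the power method embedding of [Mac23], suitably modified, gives worst-case guarantees on graphs with no cluster structure.

Our result is theoretical. The constants are large, and we have not evaluated the algorithm experimentally. Algorithm 2 uses neither a solver nor a flow computation, and it may be useful for rounding other vector relaxations of graph problems.

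## References

- [CCGGP98] M. Charikar, C. Chekuri, A. Goel, S. Guha and S. Plotkin. Approximating a finite metric by a small number of tree metrics. FOCS, 1998.
- [Chu97] F. Chung. *Spectral Graph Theory*. AMS, 1997.
- [CRT05] B. Chazelle, R. Rubinfeld and L. Trevisan. Approximating the minimum spanning tree weight in sublinear time. *SIAM J. Comput.*, 2005.
- [HHMRV24] K. Hanauer, M. Henzinger, R. Münk, H. Räcke and M. Vötsch. Expander hierarchies for normalized cuts on graphs. arXiv:2406.14111, 2024.
- [Hol07] T. Holenstein. Parallel repetition: simplifications and the no-signaling case. STOC, 2007.
- [IM98] P. Indyk and R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. STOC, 1998.
- [JL84] W. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.*, 1984.
- [KT02] J. Kleinberg and É. Tardos. Approximation algorithms for classification problems with pairwise relationships. *J. ACM*, 2002.
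- [Lau] L. C. Lau. Book manuscript, Theorem 7.17 and Lemma 7.18, as cited in [Li26].
- [Li26] Y. Li. A sharp higher-order Cheeger inequality. arXiv:2609.35369, 2026.
- [LM14] A. Louis and K. Makarychev. Approximation algorithm for sparsest $k$-partitioning. SODA, 2014.
- [LNPS23] J. Li, D. Nanongkai, D. Panigrahi and T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA, 2023. arXiv:2203.00751.
- [LOT14] J. R. Lee, S. Oveis Gharan and L. Trevisan. Multiway spectral partitioning and higher-order Cheeger inequalities. *J. ACM*, 2014. arXiv:1111.1055.
- [LRTV12] A. Louis, P. Raghavendra, P. Tetali and S. Vempala. Many sparse cuts via higher eigenvalues. STOC, 2012.
- [Mac23] P. Macgregor. Fast and simple spectral clustering in theory and practice. NeurIPS, 2023.
- [PSZ17] R. Peng, H. Sun and L. Zanetti. Partitioning well-clustered graphs: spectral clustering works! *SIAM J. Comput.*, 2017.
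- [SM00] J. Shi and J. Malik. Normalized cuts and image segmentation. *IEEE TPAMI*, 2000.
- [ST14] D. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.*, 2014.
- [SZZ26] H. Sun, Y. Zhang and Y. Zhou. Faster cluster decomposition with stronger bi-criteria guarantee. arXiv:2611.06008, 2026.
- [TPGV16] N. Tremblay, G. Puy, R. Gribonval and P. Vandergheynst. Compressive spectral clustering. ICML, 2016.
- [vL07] U. von Luxburg. A tutorial on spectral clustering. *Statistics and Computing*, 2007.

## A Omitted Proofs from Section 3

We begin with the embedding. We first analyse the $n$-dimensional embedding given by $p(\mathbf M)$, which is never computed, and then pass to its random projection.

*Proof of Lemma 3.1.* Assume that the construction of $\mathbf Z$ succeeds. Let $S_1,\dots,S_r$ be the sets that make up $U$, and let $\mathbf H=\mathbf N+K\theta\mathbf I_U$.

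Consider the vectors $x$ in the span of the bottom $r+h$ eigenvectors of $\mathbf N$ that are orthogonal to every $\mathbf D^{1/2}\mathbf 1_{S_i}$. They form a subspace of dimension at least $h$. For such an $x$, the function $f=\mathbf D^{-1/2}x$ satisfies $\sum_{v\in S_i}d(v)f(v)=0$ for each $i$. Since the $S_i$ are disjoint and $\gamma(S_i)\ge K\theta$,
$$K\theta\,x^\top\mathbf I_Ux\le\sum_{\{u,v\}\in E}w(u,v)(f(u)-f(v))^2=x^\top\mathbf Nx\le\theta\|x\|^2.$$
Hence $\mathbf H$ has at least $h$ eigenvalues that are at most $2\theta$.

Let $\mathbf Q=10\theta(\mathbf H+10\theta\mathbf I)^{-1}$. Since $\mathbf A=\mathbf D^{1/2}(\mathbf H+10\theta\mathbf I)\mathbf D^{1/2}$, we have
$$0\prec0.9\mathbf Q\preceq\mathbf M\preceq\mathbf Q\preceq\mathbf I.$$
The eigenvalues $x_1,\dots,x_n$ of $\mathbf M$ therefore lie in $(0,1]$, and at least $h$ of them are at least $0.9\cdot10/12=3/4$. Furthermore, $\mathbf H\preceq10\theta\mathbf Q^{-1}\preceq10\theta\mathbf M^{-1}$.

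The value $p(x)$ is the probability that a binomial variable with parameters $t$ and $x$ is at least $t/2$. Markov's inequality gives $p(x)\le2x$. Hoeffding's inequality gives $p(x)\le1/(4n)$ on $[0,1/4]$ and $p(x)\ge1-1/(4n)$ on $[3/4,1]$.

Let $\mathbf B=p(\mathbf M)$ and $\zeta=\mathrm{tr}(\mathbf B^2)$. Then $0\prec\mathbf B\preceq\mathbf I$ and $\zeta\ge h/2$. The quantity $p(x)^2/x$ is at most $4p(x)^2$ for $x\ge1/4$, and at most $2p(x)\le1/(2n)$ for $x<1/4$. Therefore,
$$\mathrm{tr}(\mathbf B\mathbf H\mathbf B)\le10\theta\sum_{i=1}^n\frac{p(x_i)^2}{x_i}\le10\theta\Big(4\zeta+\frac12\Big)\le50\,\theta\zeta.$$

Let $b_v$ be the column of $\mathbf B$ indexed by $v$, divided by $\sqrt{d(v)}$. These vectors are non-zero, they satisfy $\sum_vd(v)\|b_v\|^2=\zeta$, and
$$\sum_{\{u,v\}\in E}w(u,v)\|b_u-b_v\|^2+K\theta\sum_{v\in U}d(v)\|b_v\|^2=\mathrm{tr}(\mathbf B\mathbf H\mathbf B)\le50\,\theta\zeta.\tag{5}$$

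The algorithm returns $y_v=\mathbf\Pi b_v$, where $\mathbf\Pi=\mathbf X^\top/\sqrt l$. Assume that the conclusion of Lemma 2.3 holds for the points $0$, $b_v$ and $\bar b_v$, over all $v\in V$. Our two assumptions hold together with probability at least $0.9$.

Every $y_v$ is then non-zero, and $\mu(V)\ge0.81\zeta\ge0.4h$, which is the first statement. The second follows from (5), because $1.21\cdot50\,\theta\zeta\le75\,\theta\mu(V)$.

For the third statement, note that $\mathbf\Pi\bar b_v$ is a positive multiple of $\bar y_v$ with norm in $[0.9,1.1]$. If $\|\bar y_u-\bar y_v\|\le1/2$, then $\|\mathbf\Pi\bar b_u-\mathbf\Pi\bar b_v\|\le0.7$. This gives $\|\bar b_u-\bar b_v\|\le1$, and so $\langle\bar b_u,\bar b_v\rangle\ge1/2$. The total mass of such vertices $v$ is thus at most
$$1.21\cdot4\sum_{v\in V}d(v)\langle b_v,\bar b_u\rangle^2=4.84\,\|\mathbf B\bar b_u\|^2\le5.\qquad∎$$

We next analyse the partitioning procedure.

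*Proof of Lemma 3.2.* Condition on the remaining set $W$ before some step. For non-empty $P\subseteq W$, let $\Gamma_P$ be the set of points $\omega$ for which $P$ is a component of the subgraph induced by $\{u\in W:\omega\in R_u\}$. We have $\Gamma_P\subseteq R_v$ for each $v\in P$, and a search of $P$ completes exactly when $\xi\le1/a(P)$. The probability that this step outputs $P$ is therefore
$$\sum_{v\in P}\frac{a(v)}{a(W)}\cdot|\Gamma_P|\cdot\frac1{a(P)}=\frac{|\Gamma_P|}{a(W)}.$$

Let $u,v\in W$. The sets $\Gamma_P$ with $u\in P$ partition $R_u$. Those with $u,v\in P$ are disjoint subsets of $R_u\cap R_v$, and they cover it if $u$ and $v$ are adjacent. It follows that, in this step:

- the vertex $u$ is removed with probability exactly $1/a(W)$;
- both vertices are removed with probability at most $(1-\delta(u,v))/a(W)$, with equality if they are adjacent;
- if they are adjacent, exactly one is removed with probability $2\delta(u,v)/a(W)$.

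Let $\mathcal E_i$ be the event that $u$ and $v$ both remain before step $i$, and that $u$ is removed in step $i$. These events are disjoint. Summing over the steps, $u$ and $v$ lie in the same part with probability at most $(1-\delta(u,v))\sum_i\Pr[\mathcal E_i]\le1-\delta(u,v)$. If they are adjacent, they are separated with probability $2\delta(u,v)\sum_i\Pr[\mathcal E_i]\le2\delta(u,v)$.

For the running time, the expected decrease of $a(W)$ in any step is $\sum_{u\in W}a(u)/a(W)=1$. The total decrease is at most $a(V)$, so the expected number of steps is at most $a(V)=O(m)$.

A search only scans the neighbours of vertices whose total $a$-value is at most $1/\xi$. Whatever the history, its expected cost is thus of order
$$\mathbb E\big[\min\{1/\xi,a(V)\}\big]=1+\ln a(V)=O(\log n).$$
With a balanced binary tree, sampling a vertex from $W$ or deleting one takes $O(\log n)$ time. The expected total cost is $O(m\log n)$. ∎

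To combine these two results, we need to know that deleting stable sets from another set does not greatly increase its boundary.

**Lemma A.1.** *If $U$ is a union of disjoint $\alpha$-stable sets, then every $T\subseteq V$ satisfies*
$$\partial(T\setminus U)\le2\,\partial(T)+\alpha\,\mathrm{vol}(T\cap U).$$

*Proof.* Let $S_1,\dots,S_r$ be the stable sets. Then
$$\partial(T\setminus U)\le w(T\setminus U,V\setminus T)+\sum_iw(T\cap S_i,V\setminus S_i).$$
By (3), the $i$th summand is at most $2w(T\cap S_i,V\setminus T)+\alpha\,\mathrm{vol}(T\cap S_i)$. The sets $T\setminus U$ and $T\cap S_i$ partition $T$, and the claim follows. ∎

*Proof of Lemma 3.3.* Step 3 can be performed for all parts in $O(m\log n)$ time, by sorting each part by norm and sweeping. Each trial thus takes $\widetilde O(m)$ time. By construction, the selected sets are disjoint, avoid $U$ and have conductance at most $\psi=\psi(\theta)$.

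It remains to count them. Fix a trial and condition on the conclusion of Lemma 3.1. We first analyse Carve without its time limit. For a standard Gaussian variable $z$, we have $\delta(u,v)=\Pr[\,|z|\le\sigma\|\bar y_u-\bar y_v\|/2\,]$. Hence
$$2\delta(u,v)\le\sigma\|\bar y_u-\bar y_v\|\qquad\text{and}\qquad1-\delta(u,v)\le\exp\big(-\sigma^2\|\bar y_u-\bar y_v\|^2/8\big).\tag{6}$$

*The parts have small mass.* By (6) and Lemma 3.2, two vertices with $\|\bar y_u-\bar y_v\|>1/2$ share a part with probability at most $1/k$. Using the third and first statements of Lemma 3.1, and $h\le k$,
$$\mathbb E\sum_P\mu(P)^2\le5\mu(V)+\frac{\mu(V)^2}k\le\frac{14\,\mu(V)^2}h.\tag{7}$$

*The parts have small boundary.* Consider an edge $\{u,v\}$ with $\|y_u\|\le\|y_v\|$. Its contribution to $\sum_P\int_0^\infty\partial(P_\tau)\,d\tau$ is
$$w(u,v)\Big(\|y_v\|^2-\|y_u\|^2+2\|y_u\|^2\cdot\mathbf 1[u\text{ and }v\text{ are separated}]\Big).$$
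The identity
$$\|y_u-y_v\|^2=(\|y_u\|-\|y_v\|)^2+\|y_u\|\|y_v\|\,\|\bar y_u-\bar y_v\|^2$$
shows that both $\|y_v\|-\|y_u\|$ and $\|y_u\|\|\bar y_u-\bar y_v\|$ are at most $\|y_u-y_v\|$. By (6) and Lemma 3.2, the expected contribution of the edge is at most
$$(1+\sigma)\,w(u,v)\,(\|y_u\|+\|y_v\|)\,\|y_u-y_v\|.$$
The sum of $w(u,v)(\|y_u\|+\|y_v\|)^2$ over non-loop edges is at most $2\mu(V)$. Cauchy–Schwarz and the second statement of Lemma 3.1 now give
$$\mathbb E\sum_P\int_0^\infty\partial(P_\tau)\,d\tau\le(1+\sigma)\sqrt{150\,\theta}\,\mu(V)\le85\sqrt{\theta\ln k}\,\mu(V).$$

Let $c(P)=\int_0^\infty\partial(P_\tau\setminus U)\,d\tau$. By the same statement of Lemma 3.1,
$$\sum_P\int_0^\infty\mathrm{vol}(P_\tau\cap U)\,d\tau=\mu(U)\le75\mu(V)/K.$$
Applying Lemma A.1 to each $P_\tau$, we obtain
$$\mathbb E\sum_Pc(P)\le\Big(170\sqrt{\theta\ln k}+\frac{75\,\phi(\theta)}K\Big)\mu(V)=\frac{\psi\,\mu(V)}{16}.\tag{8}$$

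*Many parts yield a set.* We apply Markov's inequality to (7), to (8) and to the running time. With probability at least $0.49$, Carve finishes within its limit and
$$\sum_P\mu(P)^2\le\frac{56\,\mu(V)^2}h\qquad\text{and}\qquad\sum_Pc(P)\le\frac{\psi\,\mu(V)}4.$$
If no set is selected from $P$, then $\partial(P_\tau\setminus U)\ge\psi\,\mathrm{vol}(P_\tau\setminus U)$ for every $\tau$. Integrating gives $c(P)\ge\psi\,\mu(P\setminus U)$. The total mass of such parts is therefore at most $\mu(V)/4+\mu(U)\le\mu(V)/2$.

The other parts have total mass at least $\mu(V)/2$. By Cauchy–Schwarz, their number is at least
$$\frac{(\mu(V)/2)^2}{56\,\mu(V)^2/h}\ge\frac h{256}.$$
Each trial thus succeeds with probability at least $0.9\cdot0.49$, and with high probability some trial succeeds. ∎

We now turn to Refine. It is based on the following trimming step, which uses the network of [SZZ26].

**Lemma A.2.** *Given disjoint non-empty sets, one can find in $\widetilde O(m)$ total time, with high probability, a $6\Phi(T)$-stable subset of each given set $T$.*

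*Proof.* If $\partial(T)=0$, return $T$. Otherwise, take the edges inside $T$ with capacities $w$. Join each $v\in T$ to the source with capacity $w(v,V\setminus T)$, and to the sink with capacity $3\Phi(T)d(v)$. Edges of capacity zero are omitted.

All of the given sets share one source and one sink. We attach $n$ extra leaves to the sink, so that the failure probability in Lemma 2.4 is small in terms of $n$, and compute a single 2-fair cut. Fix a flow witnessing its fairness, and let $S$ be the part of $T$ on the sink side.

If $S$ were empty, at least $3\partial(T)/2$ units would flow from $T$ to the sink. At most $\partial(T)$ units can enter $T$ from the source, so $S$ is non-empty.

Let $A\subseteq S$. The edges joining $A$ to the source and to $T\setminus S$ cross the cut, and have total capacity $w(A,V\setminus S)$. They carry at least half of this amount into $A$. The other edges leaving $A$ have total capacity $w(A,S\setminus A)+3\Phi(T)\mathrm{vol}(A)$. Conservation of flow gives (3) with $\alpha=6\Phi(T)$. ∎

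*Proof of Lemma 3.4.* The input sets form level $0$. For $i=0,\dots,9$, we process all sets at level $i$ as follows.

1. Replace each set by the stable subset given by Lemma A.2.
2. If $i=9$, return these sets as pieces and stop. Otherwise, run $\mathrm{Split}(S,K\theta)$ on each of them.
3. If Split reports $\gamma(S)>K\theta$ for some descendant $S$ of an input set $T$, return one such $S$ and stop processing $T$.
4. For all other input sets still being processed, the two sides of each split form level $i+1$.

Every input set yields either one set with internal gap above $K\theta$, or $2^9=512$ disjoint pieces. The sets at each level are disjoint, so the total time is $\widetilde O(m)$.

Let $\alpha_0=\psi(\theta)$ and $\alpha_{i+1}=6\alpha_i+6\sqrt{K\theta}$. By Lemma A.2, (4) and induction, the sets at level $i$ have conductance at most $\alpha_i$ before trimming, and are $6\alpha_i$-stable afterwards. Since $\alpha_{i+1}+2\sqrt{K\theta}\le6(\alpha_i+2\sqrt{K\theta})$, inequality (2) gives
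$$6\alpha_i\le6^{10}\big(\psi(\theta)+2\sqrt{K\theta}\big)\le\phi(\theta)\qquad\text{for all }i\le9.$$
Thus every returned set is $\phi(\theta)$-stable. ∎

Finally, we prove the invariant of the main loop.

*Proof of Lemma 3.5.* There are polynomially many calls to Split, FindSets and Refine, each using fresh randomness. By the union bound, we may assume that they all succeed.

Initially, $\mathcal F$ consists of the components of $G$, which are $0$-stable. Since the weights are integers, every cut of a component has ratio at least $2/\mathrm{vol}(V)$ to the volume of its smaller side. By Cheeger's inequality, every non-zero eigenvalue of $\mathbf N$ is at least $2/\mathrm{vol}(V)^2$. The multiplicity of zero is the number of components, and so $|\mathcal F|\ge\kappa(\mathrm{vol}(V)^{-2})$.

Now consider a phase with scale $\theta$ which does not return in Step 2. By induction, the sets in $\mathcal O$ are $\phi(\theta/4)$-stable. They have internal gap above $K\theta$, so they are certified at scale $\theta$. By Lemmas 3.3 and 3.4, $\mathcal C$ always consists of disjoint certified sets, and $\mathcal F$ always consists of disjoint $\phi(\theta)$-stable sets. At the start and end of every round, we have $\mathcal O\subseteq\mathcal F$ and $|\mathcal C|\le|\mathcal F|$.

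Suppose for a contradiction that $|\mathcal F|<\kappa(\theta)$ at the end of Step 4. The size of $\mathcal F$ does not decrease during that step, so $h=\kappa(\theta)-|\mathcal C|$ is at least $1$ throughout it. At the start of each round we have $\lambda_{|\mathcal C|+h}\le\theta$, and FindSets returns at least $h/256$ sets.

Fewer than $h/512$ of these sets are broken into pieces, since otherwise $|\mathcal F'|\ge\kappa(\theta)$. Hence at least $h/512$ certified sets join $\mathcal C$, and the round multiplies $h$ by at most $1-1/512$. Initially $h\le k$, so after more than $512\ln k$ rounds we have $h<1$. This is a contradiction.

Therefore $|\mathcal F|\ge\kappa(\theta)$ after Step 4. Step 5 can be carried out because $|\mathcal O|<k$, and it preserves this bound because $\kappa(\theta)\le k$. ∎
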